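\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\title[Cohomology near the virtual cohomological dimension]{Near its virtual cohomological dimension, the cohomology of the mapping class group comes from deep in the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
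\DeclareMathOperator{\Hur}{Hur}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\begin{document}

\begin{abstract}
We prove that in degrees $i\geq 4g-8$, every weight of $H^i(\M_g;\Q)$ exceeds $i$ by an amount linear in $g$. Thus for large $g$ there is no pure or interior cohomology in these degrees, and every homology class can be pushed into the locus of surfaces with linearly many arbitrarily short geodesics. The weight bound extends to symplectic coefficients. The proof combines Hurwitz spaces with the finite-dimensionality of the first few Fomin--Kirillov algebras.
\end{abstract}
\maketitle

\section{Introduction}

For $g\geq 2$, write $\M_g$ for the moduli space of smooth curves of genus $g$. Its rational cohomology is that of the mapping class group $\Mod_g$, and by Harer \cite{Ha} it is zero above degree $4g-5$. Church--Farb--Putman \cite{CFP1} and Morita--Sakasai--Suzuki \cite{MSS} showed that it is also zero in degree $4g-5$. Conjectures of Kontsevich \cite{Ko} and Church--Farb--Putman \cite{CFP2} predicted that $H^{4g-6-k}(\M_g;\Q)=0$ whenever $g$ is large compared with $k$. This was disproved for $k=0$ by Chan--Galatius--Payne \cite{CGP}, for $k=2$ by Payne--Willwacher \cite{PW1}, and by now for all $0\leq k\leq 73$ except $1,4,7,71$ \cite{PW2,CLPW}.

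The weights of $H^i(\M_g;\Q)$ lie between $i$ and $6g-6$, and the counterexamples just cited all have weight within $15$ of the maximum. They are found with graph complexes whose input is the low-degree cohomology of the spaces $\Mbar_{h,n}$. To reach the weights close to $i$ in this way one would need that cohomology in degrees close to $2g$, where it is unknown. These weights include the \emph{interior cohomology}, the image of $H^i_c\to H^i$, which is the counterpart of the cuspidal cohomology of an arithmetic group.

We show that for $k\leq 2$ the vanishing conjecture is correct at this end of the weight filtration, in a range of weights that grows linearly with $g$. Let $\V$ be the weight $1$ local system on $\M_g$ with fiber $H^1(C;\Q)$.

\begin{theorem}\label{theorem:main}
Let $g\geq 2$, $m\geq 0$ and $4g-8\leq i\leq 4g-5$. Every weight of $H^i(\M_g;\V^{\otimes m})$ is at least $i+m+d$, where $d$ is given by the following table.
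\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|cccc}
i&4g-5&4g-6&4g-7&4g-8\\ \hline
d&\left\lfloor\frac{2g-1-m}{2}\right\rfloor&\left\lfloor\frac{2g-3-4m}{4}\right\rfloor&\left\lfloor\frac{2g-10-12m}{9}\right\rfloor&\left\lfloor\frac{2g-37-40m}{29}\right\rfloor
\end{array}
\]
\end{theorem}

The main cases are $i=4g-7$ and $i=4g-8$. For trivial coefficients the theorem has the following consequences, which make no reference to weights.

\begin{corollary}\label{corollary:main}\leavevmode
\begin{enumerate}[(i)]
\item Let $i$ and $d$ be as in Theorem~\ref{theorem:main}, with $m=0$. For every $\varepsilon>0$, each class in $H_i(\M_g;\Q)$ is represented by a cycle in the locus of hyperbolic surfaces having at least $d$ simple closed geodesics shorter than $\varepsilon$.
\item If $g\geq 33$, then $H^i(\Mbar_g;\Q)\to H^i(\M_g;\Q)$ is zero for $i\geq 4g-8$, and $H^q(\Mbar_g;\Q)\to H^q(\partial\Mbar_g;\Q)$ is injective for $q\leq 2g+2$. If $g\geq 10$, the same holds for $i\geq 4g-7$ and $q\leq 2g+1$. In these degrees $\M_g$ has no interior cohomology.
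\end{enumerate}
\end{corollary}

Arbarello--Cornalba \cite{AC} deduced the injectivity in (ii) for $q\leq 2g-2$ from the vanishing of $H^q_c(\M_g;\Q)$. That argument cannot give (ii), since $H^{2g}_c$ and $H^{2g+2}_c$ grow exponentially with $g$.

Theorem~\ref{theorem:main} falls short of deciding whether $H^{4g-7}(\M_g;\Q)$ vanishes: it removes about one ninth of the possible weights. The method also stops at degree $4g-8$. One more degree would require the sixth Fomin--Kirillov algebra to be finite-dimensional, which is not expected.

Several ingredients of the proof are due to others. The stratification by pole order goes back to Arbarello \cite{Ar}. Our cells come from B\"odigheimer's slit models \cite{ABE}, and the combinatorics in Lemma~\ref{lemma:perverse} is a form of the Koszul property found by Visy and by Bianchi (see \cite{Bi1}). The connection between Hurwitz spaces, quadratic or Nichols algebras, and perverse sheaves is due to Ellenberg--Tran--Westerland \cite{ETW} and Kapranov--Schechtman \cite{KS2}. Canning--Larson \cite{CL} used covers of degree at most $5$ to control pure cohomology in low genus. What we add is that each square in a word of transpositions lowers the weight by one, and that the Fomin--Kirillov relations force a long word to contain many squares.

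For $\SL(n,\Z)$, the vanishing conjecture of \cite{CFP2} was recently proved by Deng \cite{Den} using automorphic forms. Theorem~\ref{theorem:main} recovers part of the analogy with arithmetic groups: in these degrees, the conjecture for $\Mod_g$ can fail only because of highly degenerate curves.

\section{Background}

We fix notation and state the results that we will quote. All cohomology is rational, and moduli spaces are treated as stacks.

\para{Weights} The weights of $H^q(\M_g;\V^{\otimes m})$ are at least $q+m$, and those of $H^q_c(\M_g;\V^{\otimes m})$ are at most $q+m$. We use two standard facts about mixed Hodge modules \cite{Sa}, with the convention that $\Q[N]$ is perverse on a smooth variety of dimension $N$.
\begin{enumerate}[(W1)]
\item The weight filtration $W_\bullet\G$ of a mixed Hodge module is a filtration by perverse subsheaves, compatible with direct sums and with restriction to analytic open sets. The weights of $H^j_c(W_w\G)$ are at most $w+j$.
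\item Let $U$ be a polydisc with coordinates $t_1,\ldots,t_N$, and let $\iota$ be the inclusion of $\{t_1\cdots t_r\neq 0\}$. For $I\subset\{1,\ldots,r\}$, let $D_I$ be the locus where $t_a=0$ for all $a\in I$. Then
\[\operatorname{gr}^W_{N-s}\iota_!\Q[N]=\bigoplus_{|I|=s}\Q_{D_I}[N-s].\]
\end{enumerate}

\para{Words in transpositions} For $\sigma\in S_n$, let $|\sigma|$ be the least number of transpositions with product $\sigma$. The \emph{height} of a transposition $(a\,l)$ with $a<l$ is $l$. Every $\sigma$ is uniquely a product of transpositions of strictly increasing height. This is its \emph{normal form}, and it has $|\sigma|$ letters.

Fix a total order on transpositions that refines height, and order words lexicographically. If $|\rho|=2$, then $\rho$ has two or three factorizations into two transpositions, and by inspection the normal form is the smallest. Applying this to adjacent letters shows that the normal form of any $\sigma$ is its smallest factorization with $|\sigma|$ letters.

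\para{Hurwitz spaces} Fix $n\geq 2$ and set $b=2g+n-1$. Let $\Hur_n$ be the variety of quadruples $(C,p,v,f)$, where $C$ is a smooth curve of genus $g$, $v$ is a nonzero tangent vector at $p\in C$, and $f$ is a regular function on $C-\{p\}$ with leading term $z^{-n}$ in a local coordinate $z$ at $p$ satisfying $dz(v)=1$. Let $\Hur_{n,m}$ parametrize in addition $m$ points $q_1,\ldots,q_m\in C-\{p\}$, which may coincide. Recording the finite branch divisor of $f$ and the \emph{marked values} $f(q_s)$ gives a quasi-finite map
\[\beta\colon \Hur_{n,m}\longrightarrow Y=\Sym^b(\C)\times\C^m.\]
Stratify $Y$ by the coincidences among the $b+m$ points. Over each stratum $\beta$ is a finite covering. From now on, \emph{constructible} refers to this stratification.

The vector $v$ selects a branch of $f^{1/n}$ near $p$, and so numbers the sheets of $f$ far down in the lower half-plane. List the distinct branch points by real part, breaking ties by imaginary part, and join them to this region by parallel, nearly vertical rays. By the Riemann existence theorem, the covers with a given branch divisor correspond to the tuples $(\sigma_1,\ldots,\sigma_s)$ in $S_n$ whose product is a fixed $n$-cycle and in which $|\sigma_a|$ is the multiplicity of the $a$th branch point. A marked point over a regular value is specified in the same way by a sheet number.

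Suppose that consecutive branch points on a vertical line move together. The covers converge in $\Hur_n$ exactly when the corresponding permutations satisfy
\begin{equation}\label{eq:collision}
|\sigma_a\cdots\sigma_{a'}|=|\sigma_a|+\cdots+|\sigma_{a'}|,
\end{equation}
and in the limit these entries are replaced by their product. Indeed, by Riemann--Hurwitz, \eqref{eq:collision} says that a small disc around the colliding points has a union of discs as its preimage. See \cite{Bi2} for a detailed treatment.

\para{Fomin--Kirillov algebras} The algebra $\E_n$ has generators $u_{ab}=-u_{ba}$ for distinct $a,b\in\{1,\ldots,n\}$, subject to the relations
\[u_{ab}^2=0,\qquad u_{ab}u_{cd}=u_{cd}u_{ab},\qquad u_{ab}u_{bc}+u_{bc}u_{ca}+u_{ca}u_{ab}=0\]
for distinct indices. Write $[s]=1+t+\cdots+t^{s-1}$.

\begin{theorem}[Fomin--Kirillov \cite{FK}, Fomin--Procesi \cite{FP}]\label{theorem:FK}\leavevmode
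\begin{enumerate}[(i)]
\item The Hilbert series of $\E_2,\E_3,\E_4,\E_5$ are $[2]$, $[2]^2[3]$, $[2]^2[3]^2[4]^2$ and $[4]^4[5]^2[6]^4$.
\item As a graded vector space, $\E_n$ is the tensor product of $\E_{n-1}$ with the subalgebra generated by $u_{1n},\ldots,u_{n-1,n}$.
\end{enumerate}
\end{theorem}

\noindent The series for $\E_5$ is a computer calculation of Roos, reported in \cite{FK}. Let $N_n$ be the top degree of $\E_n$, with $N_1=0$, and put $c_n=N_n-N_{n-1}+1$. Thus
\[(N_2,N_3,N_4,N_5)=(1,4,12,40),\qquad (c_2,c_3,c_4,c_5)=(2,4,9,29).\]
By (ii), every monomial of length $c_n$ in $u_{1n},\ldots,u_{n-1,n}$ is zero.

\para{Restriction to a real subspace} The last input is the following.

\begin{theorem}[Kapranov--Schechtman \cite{KS1}]\label{theorem:KS}
Let $\G$ be a perverse sheaf on $\C^N$ that is constructible with respect to the complexification of an arrangement of linear hyperplanes in $\R^N$. Then $H^q_c(\R^N;\G)=0$ for $q\neq 0$.
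\end{theorem}

\noindent This is the Verdier dual of the result in \cite[\S2]{KS1} that the local cohomology of such a perverse sheaf along $\R^N$ is a single sheaf, constant on each face of the arrangement.

\section{Proof of Theorem~\ref{theorem:main}}

We first bound the weights of the Hurwitz spaces with $n\leq 5$, and then pass to $\M_g$.

\para{Long words contain many squares} Let $A_n$ be the algebra with one generator $x_\tau$ for each transposition $\tau\in S_n$, and one relation
\begin{equation}\label{eq:relation}
\sum_{\tau\tau'=\rho}x_\tau x_{\tau'}=0
\end{equation}
for each $\rho\in S_n$ with $|\rho|=2$. Up to signs this is Kirillov's three-term relation algebra \cite{Ki}. It is graded by word length and by the product in $S_n$. A \emph{square} in a word is a pair of equal adjacent letters.

\begin{lemma}\label{lemma:squares}
Let $2\leq n\leq 5$ and $r\geq 1$. Suppose that a word of length $b$ is cut into at most $e$ blocks, where $b>eN_n+c_n(r-1)$. By applying \eqref{eq:relation} inside blocks, it can be rewritten as a linear combination of words that each contain $r$ disjoint squares, with every square lying inside a block.
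\end{lemma}

\begin{proof}
Let $J\subset A_n$ be the ideal generated by all $x_\tau^2$. Let $\mathrm{Cl}$ be the Clifford algebra on anticommuting generators $\gamma_1,\ldots,\gamma_n$ with $\gamma_a^2=1$. The elements $\gamma_a-\gamma_{a'}$ are invertible, and they anticommute when their indices are disjoint. Also,
\[(\gamma_1-\gamma_2)(\gamma_2-\gamma_3)=\gamma_1\gamma_2+\gamma_2\gamma_3+\gamma_3\gamma_1-1\]
is invariant under cyclic permutation of the indices. Hence $u_{aa'}\mapsto x_{(a\,a')}\otimes(\gamma_a-\gamma_{a'})$ defines a homomorphism $\E_n\to (A_n/J)\otimes\mathrm{Cl}$, and a monomial that vanishes in $\E_n$ gives a monomial in $J$. By Theorem~\ref{theorem:FK}, a word of $c_l$ letters of height $l$ is therefore equal in $A_n$ to a combination of words containing a square.

Each relation \eqref{eq:relation} expresses a pair of letters of increasing height in terms of lexicographically larger pairs. So we may assume that heights weakly decrease along each block. Divide the letters of height $l$ in each block into consecutive pieces of length $c_l$, leaving at most $c_l-1=N_l-N_{l-1}$ letters over. In total at most $eN_n$ letters are left over. Since $c_l\leq c_n$, there are at least $r$ pieces. Rewrite each of them as in the previous paragraph.
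\end{proof}

\para{Vertical slices} For $x\in\Sym^b(\R)\times\R^m$, let $L_x\subset Y$ be the set of configurations with real part $x$. The \emph{width} of $x$ is the number of distinct real numbers occurring in it. If the width is $j$, the configurations in $L_x$ lie on $j$ fixed vertical lines. For a constructible complex $\G$ on $Y$, set
\[E^q_x(\G)=H^q_c(L_x;\G).\]

\begin{lemma}\label{lemma:slices}\leavevmode
\begin{enumerate}[(i)]
\item $\G$ is perverse if and only if $E^q_x(\G)=0$ for all $x$ and all $q\neq 0$.
\item If $\G$ is perverse and $E^0_x(\G)=0$ for all $x$ of width $j$, then $H^j_c(Y;\G)=0$. In particular, $H^j_c(Y;\G)=0$ for $j\leq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\G$ is perverse. Let $N=b+m$, and let $\pi\colon\C^N\to Y$ be the quotient by $S_b$. Then $\G$ is a summand of $\pi_*\pi^*\G$. Since $\pi$ is finite, it is a summand of $\pi_*\G'$, where $\G'={}^pH^0(\pi^*\G)$ is constructible for the braid arrangement. The set $\pi^{-1}(L_x)$ is a disjoint union of affine spaces $\tilde x+\sqrt{-1}\,\R^N$ with $\tilde x$ real. A thin tube around one of them meets only the hyperplanes through $\tilde x$, and is homeomorphic as a stratified space to $\C^N$ with this subarrangement. After multiplying by $\sqrt{-1}$, Theorem~\ref{theorem:KS} applies to $\G'$. This gives the vanishing in (i).

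It follows that $E^q_x(\G)=E^0_x({}^pH^q\G)$ for every constructible complex $\G$. For the converse it is thus enough to show that a nonzero perverse sheaf has some $E^0_x\neq 0$. Choose a stratum of maximal dimension $j$ in its support, and a configuration $x$ of real numbers in that stratum. Configurations in the support have at most $j$ distinct points, so $L_x$ meets the support in a copy of $\R^j$. There the perverse sheaf is a nonzero local system in degree $-j$, so $E^0_x\neq 0$.

For (ii), decompose $\Sym^b(\R)\times\R^m$ into cells according to the order and the coincidences of the points. If $x$ has width $j$, its cell is a copy of $\R^j$, and the preimage of this cell in $Y$ is the stratified product $\R^j\times L_x$. The compactly supported cohomology of $\G$ on this preimage is $E^0_x(\G)$, placed in degree $j$. The long exact sequences of the decomposition give (ii).
\end{proof}

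We will apply this to the complex of mixed Hodge modules
\[\F=\beta_!\Q[b+m],\qquad\text{for which}\qquad E^q_x(\F)=H_c^{b+m+q}(\beta^{-1}(L_x)).\]

\begin{lemma}\label{lemma:perverse}
For all $n\geq 2$ and $m\geq 0$, the complex $\F$ is perverse.
\end{lemma}

\begin{proof}
Fix $x$. Let $X\subset\Hur_n$ be the set of covers whose branch divisor has the real part prescribed by $x$. The fiber of $\beta^{-1}(L_x)\to X$ is a product of $m$ graphs $f^{-1}(\ell)$, where each $\ell$ is a vertical line. Such a graph has no compact components, so its compactly supported cohomology lies in degree $1$. It is a proper deformation retract of the preimage of a narrow closed strip around $\ell$, and these preimages form a locally trivial family of surfaces over $X$. Hence $E^q_x(\F)=H_c^{b+q}(X;\mathbb L)$ for a local system $\mathbb L$ on $X$.

The space $X$ is a finite union of open cells. A cell is specified by a tuple $(\sigma_1,\ldots,\sigma_s)$, and its coordinates are the imaginary parts of the $s$ branch points. Assign to it the word of length $b$ obtained by concatenating the normal forms of the $\sigma_a$, and let $X_w$ be the union of the cells with word $w$. By \eqref{eq:collision} and the minimality of normal forms, passing to a face cannot increase the word. So $\bigcup_{w'\leq w}X_{w'}$ is closed.

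The set $X_w$ consists of the $b$-dimensional cell $w$ together with some of its faces. Two neighboring branch points on the same line may collide in $X_w$ precisely when the height increases from the first letter to the second, and any set of such collisions may occur at once. If there are $e$ such positions, then
\[X_w\cong\R^{b-e}\times[0,\infty)^e.\]
Thus $H^*_c(X_w;\mathbb L)$ is zero if $e>0$, and lies in degree $b$ if $e=0$. We conclude that $H^*_c(X;\mathbb L)$ lies in degree $b$, and Lemma~\ref{lemma:slices}(i) applies.
\end{proof}

\para{Squares lower the weight} We can now prove the central estimate.

\begin{proposition}\label{proposition:hurwitz}
The group $H_c^{b+j}(\Hur_n;\V^{\otimes m})$ is zero for $j\leq 0$. If $j\geq 1$, $n\leq 5$, $r\geq 1$ and
\[b>(j+m)N_n+c_n(r-1),\]
then its weights are at most $b+j+m-r$.
\end{proposition}

\begin{proof}
By Deligne's decomposition theorem, the compactly supported direct image of $\Q$ along the family of curves $C-\{p\}$ splits as $\V[-1]\oplus\Q(-1)[-2]$. So the group in question is a summand of
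\[H_c^{b+j+m}(\Hur_{n,m})=H_c^j(Y;\F).\]
The first assertion follows from Lemmas~\ref{lemma:slices} and~\ref{lemma:perverse}.

For the second, set $N=b+m$ and $\F'=W_{N-r}\F$. We claim that
\begin{equation}\label{eq:onto}
E^0_x(\F')\longrightarrow E^0_x(\F)\quad\text{is surjective for every $x$ of width $j$.}
\end{equation}
Granting this, Lemma~\ref{lemma:slices}(i) gives $E^0_x(\F/\F')=0$ for these $x$, and then Lemma~\ref{lemma:slices}(ii) gives $H^j_c(Y;\F/\F')=0$. So $H^j_c(Y;\F)$ is a quotient of $H^j_c(Y;\F')$, whose weights are at most $N-r+j$ by (W1).

To prove \eqref{eq:onto}, decompose the $N$-dimensional space $\beta^{-1}(L_x)$ into open cells as before, now also recording the positions of the marked values. Orient the cells by listing imaginary parts in order. The group $E^0_x(\F)=H^N_c(\beta^{-1}(L_x))$ is spanned by the classes of the top cells, on which all $N$ points are distinct. A top cell consists of a word of $b$ transpositions, together with a position and a sheet number for each marked point. The $j-1$ changes of vertical line and the $m$ marked values cut the word into at most $j+m$ blocks.

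Consider a cell of codimension one at which two branch points have collided, with monodromy $\rho$. The top cells adjacent to it correspond to the factorizations $\rho=\tau\tau'$. They agree in all other data, and they have the same incidence sign. So the classes of the top cells satisfy \eqref{eq:relation} inside each block. By Lemma~\ref{lemma:squares}, it suffices to treat a top cell $w$ whose word contains $r$ disjoint squares, each inside a block.

Let $y\in L_x$ be a configuration obtained from this cell by colliding the two branch points in each of the $r$ squares, and no other points. Choose a small polydisc $U\subset Y$ around $y$. For each colliding pair $\{z,z'\}$ we take as coordinates $z+z'$ and $t=(z-z')^2$; the other points give the remaining coordinates. Call the $r$ squared differences $t_1,\ldots,t_r$. Two points on a vertical line have $t\leq 0$, so
\begin{equation}\label{eq:corner}
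U\cap L_x\cong(-1,0]^r\times\R^{N-r},
\end{equation}
with the first $r$ coordinates given by the $t_a$.

Let $U^\circ=\{t_1\cdots t_r\neq 0\}\subset U$, with inclusion $\iota$. A loop around $t_a=0$ exchanges two branch points with the same transposition $\tau$, and the resulting Hurwitz move fixes $(\tau,\tau)$. So the component of $\beta^{-1}(U^\circ)$ meeting the cell $w$ maps isomorphically to $U^\circ$. Since $|\tau\tau|\neq 2$, it has no limit points over $U-U^\circ$, by \eqref{eq:collision}. It is therefore open and closed in $\beta^{-1}(U)$, and gives a direct summand
\[\mathcal L=\iota_!\Q[N]\subset\F|_U.\]
The group $H^0_c(U\cap L_x;\mathcal L)=H_c^N(U^\circ\cap L_x)$ is one-dimensional, and extension by zero takes a generator to the class of $w$.

Now apply (W2). If $|I|<r$, then by \eqref{eq:corner} the set $D_I\cap L_x$ has a half-open interval as a factor, so its compactly supported cohomology vanishes. Hence
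\[H^0_c(U\cap L_x;W_{N-r}\mathcal L)\longrightarrow H^0_c(U\cap L_x;\mathcal L)\]
is an isomorphism. Since $W_{N-r}\mathcal L\subset\F'|_U$, the class of $w$ comes from $E^0_x(\F')$. This proves \eqref{eq:onto}.
\end{proof}

\para{From Hurwitz spaces to $\M_g$} Write $i=4g-6-k$ and $\nu=k+3$, so that $2\leq\nu\leq 5$. The number in Theorem~\ref{theorem:main} is
\[d=\left\lfloor\frac{2g+\nu-2-(m+1)N_\nu}{c_\nu}\right\rfloor.\]
There is nothing to prove unless $d\geq 1$, so assume this. In the rest of the proof, cohomology has coefficients in $\V^{\otimes m}$. Call a space $Z$ over $\M_g$ \emph{deep} if for every $q\leq 2g+k$, the weights of $H^q_c(Z)$ are at most $q+m-d$. By Poincar\'e duality, it is enough to show that $\M_g$ is deep.

Let $B_n$ be the space of triples $(C,p,[f])$, where $f$ has a pole of order exactly $n$ at $p$ and no other poles, and $[f]$ is its class under $f\mapsto\lambda f+\mu$. We first show that $B_n$ is deep for every $n\geq 2$.

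Let $q\leq 2g+k$ and put $j=q+3-b$, so that $j\leq\nu+1-n$. We claim that
\begin{equation}\label{eq:hurweights}
\text{the weights of $H_c^{q+3}(\Hur_n)$ are at most $q+2+m-d$.}
\end{equation}
If $j\leq 0$, the group is zero by Proposition~\ref{proposition:hurwitz}. Otherwise $n\leq\nu$. The values $1,4,12,40$ satisfy $N_\nu\geq(\nu+1-n)N_n+\nu-n$, and therefore
\[c_nd\leq c_\nu d\leq 2g+\nu-2-(m+1)N_\nu\leq b-1-(j+m)N_n.\]
So Proposition~\ref{proposition:hurwitz} applies with $r=d+1$, and gives \eqref{eq:hurweights}.

The space $\Hur_n$ is an affine line bundle over the $\C^*$-bundle of nonzero tangent vectors at $p$ on $B_n$. The Gysin sequence thus takes the form
\[H_c^{q-2}(B_n)(-1)\longrightarrow H_c^q(B_n)\longrightarrow H_c^{q+3}(\Hur_n)(1).\]
By \eqref{eq:hurweights} and induction on $q$, both outer terms have weights at most $q+m-d$. So $B_n$ is deep.

Finally, let $P\to\M_{g,1}$ be the bundle of lines in the $g$-dimensional vector spaces $H^0(C,\mathcal O(2g\,p))/\C$. The order of the pole at $p$ stratifies $P$ by the spaces $B_2,\ldots,B_{2g}$; order $1$ does not occur because $g>0$. The long exact sequences of this stratification show that $P$ is deep. The map $P\to\M_g$ is smooth, projective and surjective, so $H^q_c(\M_g)$ injects into $H^q_c(P)$. Hence $\M_g$ is deep, and Theorem~\ref{theorem:main} follows. \qed

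\begin{proof}[Proof of Corollary~\ref{corollary:main}]
For (i) we may assume that $d\geq 1$. Let $\iota\colon\M_g\to\Mbar_g$ be the inclusion. By Deligne \cite{De}, the image of $H^i(\Mbar_g;\tau_{\leq d-1}R\iota_*\Q)$ in $H^i(\M_g;\Q)$ is $W_{i+d-1}$, which is zero by Theorem~\ref{theorem:main}. So $H^i(\M_g;\Q)$ injects into $H^i(\Mbar_g;\tau_{\geq d}R\iota_*\Q)$.

The complex $\tau_{\geq d}R\iota_*\Q$ is supported on the curves with at least $d$ nodes. Thus for any neighborhood $U$ of this locus, the injection factors through $H^i(U\cap\M_g;\Q)$. Dually, $H_i(U\cap\M_g;\Q)$ surjects onto $H_i(\M_g;\Q)$. Take $U$ to be the set of stable curves on which the nodes and the simple closed geodesics shorter than $\varepsilon$ together number at least $d$.

For (ii), the hypotheses on $g$ give $d\geq 1$ in each relevant degree up to $4g-5$, and the higher cohomology vanishes by \cite{Ha}. So $H^i(\M_g;\Q)$ has no weight $i$, and $H^q_c(\M_g;\Q)$ has no weight $q$. Since the cohomology of $\Mbar_g$ is pure, the maps $H^i(\Mbar_g)\to H^i(\M_g)$ and $H^q_c(\M_g)\to H^q(\Mbar_g)$ are zero. The image of the second is the kernel of restriction to $\partial\Mbar_g$. The last assertion holds because $H^*_c(\M_g)\to H^*(\M_g)$ factors through $H^*(\Mbar_g)$.
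\end{proof}

\end{document}
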